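\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dd}{d}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\dbL}{\mathbb{L}}
\newcommand{\dbC}{\mathbb{C}}
\newcommand{\dbA}{\mathbb{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\rmH}{\mathrm{H}}

\begin{document}

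\title[The Atiyah conjecture for Galois groups]{The Atiyah conjecture \\ for maximal pro-$p$ Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the pro-$p$ Atiyah conjecture for the maximal pro-$p$ Galois group $G$ of an arbitrary field, at every prime $p$.
We also prove its analogue in characteristic zero, and determine the asymptotic multiplicities of the elementary divisors of the coinvariants of every finitely presented $\Z_p[\![G]\!]$-module.
These multiplicities are integers, or half-integers when $p=2$ and the field is formally real.
If $G$ is torsion-free, its completed group algebras over $\F_p$ and $\Z_p$ embed in division rings.
The results extend to torsion-free virtually 1-cyclotomic pro-$p$ groups.
Finally, every abstract subgroup of the absolute Galois group of a non-real field satisfies the strong Atiyah conjecture.
\end{abstract}

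\maketitle

\section{Introduction}\label{sec:intro}

Fix a prime $p$.
We write $G_{\K}$ for the absolute Galois group of a field $\K$, and $G_{\K}(p)=\Gal(\K(p)/\K)$ for its largest pro-$p$ quotient.
The cohomology of $G_{\K}(p)$ has been studied intensively.
Much less is known about the completed group algebra of $G_{\K}(p)$ as a ring, beginning with whether it has zero divisors.

For a pro-$p$ group $G$ and a finitely presented $\F_p[\![G]\!]$-module $M$, the limit
\begin{equation}\label{eq:gradient}
 \lim_U\frac{\dim_{\F_p}M_U}{[G:U]}
\end{equation}
exists. Here $M_U$ is the module of coinvariants, and $U$ runs through the open subgroups of $G$, directed by reverse inclusion.
The {\sl pro-$p$ Atiyah conjecture} predicts that \eqref{eq:gradient} is an integer if $G$ is torsion-free, and that in general its denominator is controlled by the torsion of $G$ (see \cite[Conj.~11.1]{jaikin:survey} and \cite[\S~5.2]{JS}).
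It implies that $\F_p[\![G]\!]$ is a domain for torsion-free $G$.

For torsion-free $p$-adic analytic groups the conjecture holds, together with its analogue in characteristic zero (see \cite{harris,FL,BLLS}).
A.~Jaikin-Zapirain and M.~Shusterman deduced it for finitely generated groups which are residually torsion-free analytic, and thereby for Demushkin groups \cite[\S~5.2]{JS}.
Jaikin-Zapirain and H.~Souza proved it for finitely generated torsion-free virtually free-by-$\Z_p$ groups \cite{JSouza}; see \cite{FN} for related results on automorphism groups.
On the Galois side, G.~Carlsson and R.~Joshua showed that the absolute Galois group of a field with an algebraically closed subfield is an inverse limit of torsion-free virtually abelian groups \cite{CJ}.
For such fields, the integrality of \eqref{eq:gradient} can be obtained by combining their argument with that of \cite{JS}.

We settle the conjecture for $G_{\K}(p)$ with no hypothesis on $\K$: the field need not contain roots of unity, and the group need not be finitely generated.
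(The conjecture for arbitrary pro-$p$ groups is not addressed here.)
In fact we prove a finer statement, with integral coefficients.
Let $\calO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field $k$.
Given a finitely presented $\calO[\![G]\!]$-module $M$ and an open subgroup $U$ of $G$, write
\begin{equation}\label{eq:divisors}
 M_U\simeq\calO^{a_\infty(U)}\oplus\bigoplus_{j\geq1}(\calO/\pi^j)^{a_j(U)},
\end{equation}
and let $\dd(M_U)=\dim_k M_U/\pi M_U$ be the total number of cyclic summands.

\begin{thm}\label{thm:galois}
Let $\K$ be a field and $G=G_{\K}(p)$.
Put $e=2$ if $p=2$ and $\K$ is formally real, and $e=1$ otherwise.
For every finitely presented $\calO[\![G]\!]$-module $M$ the following hold.
\begin{itemize}
 \item[(i)] For each $j\in\{1,2,\ldots,\infty\}$ the limit $m_j=\lim_U a_j(U)/[G:U]$ exists, and it lies in $\frac1e\Z$.
 \item[(ii)] All but finitely many $m_j$ vanish, and
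 \[ m_\infty+\sum_{j\geq1}m_j=\lim_U\frac{\dd(M_U)}{[G:U]}.\]
\end{itemize}
\end{thm}

For $\calO=\Z_p$ and $pM=0$ this is the pro-$p$ Atiyah conjecture for $G_{\K}(p)$.
The case $j=\infty$ is its analogue in characteristic zero, where the existence of the limit is part of the assertion.
Part (ii) says that finite cyclic summands of large order have total density zero.
The denominator $2$ occurs for every formally real field (see Example~\ref{ex:real}).

\begin{cor}\label{cor:division}
If $G=G_{\K}(p)$ is torsion-free, then $k[\![G]\!]$ and $\calO[\![G]\!]$ embed in division rings.
In particular, they have no zero divisors.
\end{cor}

The limit \eqref{eq:gradient} exists because the quotient in it can only decrease when $U$ shrinks.
This fails in characteristic zero, and even modulo powers of $\pi$ (see Example~\ref{ex:nonmonotone}).
We replace it with a weighted count of lengths, which is monotone under passage to a subgroup of index $p$.
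This part of the argument needs no assumption on the group.

\begin{thm}\label{thm:convergence}
Let $G$ be any pro-$p$ group, and let $M$ be a finitely presented $\calO[\![G]\!]$-module.
Then $a_j(U)/[G:U]$ converges for every finite $j\geq1$.
\end{thm}

For the integrality of the limits, and for $j=\infty$, we use a formal version of Kummer theory called {\sl 1-cyclotomicity} (see Definition~\ref{def:cyc}).
It suffices that some open subgroup has this property.

\begin{thm}\label{thm:cyc}
Let $G$ be a torsion-free pro-$p$ group with an open 1-cyclotomic subgroup.
\begin{itemize}
 \item[(i)] $G$ is an inverse limit of torsion-free solvable $p$-adic analytic groups.
 \item[(ii)] The conclusions of Theorem~\ref{thm:galois} hold for $G$, with $e=1$.
 \item[(iii)] The rings $k[\![G]\!]$ and $\calO[\![G]\!]$ embed in division rings.
\end{itemize}
\end{thm}

Our last result concerns ordinary group algebras.
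For a torsion-free abstract group $\Gamma$, the {\sl strong Atiyah conjecture} asserts that every matrix over $\dbC[\Gamma]$ has integral von Neumann rank.
The related zero divisor conjecture of I.~Kaplansky has recently been disproved in positive characteristic \cite{openai,ivanov}.

\begin{thm}\label{thm:abstract}
Let $\K$ be a field which is not formally real, and let $\Gamma$ be a subgroup of $G_{\K}$, not necessarily closed.
Then $\Gamma$ satisfies the strong Atiyah conjecture, and $F[\Gamma]$ embeds in a division ring for every field $F$.
\end{thm}

\medskip
{\small Section~\ref{sec:analytic} collects what we need about modules over analytic groups.
Section~\ref{sec:growth} contains the weighted count (\S~\ref{ssec:indexp}) and the proof of Theorem~\ref{thm:convergence}.
In Section~\ref{sec:cyc} we construct torsion-free quotients (\S~\ref{ssec:quotients}), establish a lower bound for coinvariants (\S~\ref{ssec:lower}), and prove Theorem~\ref{thm:cyc}.
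The statements about fields are deduced in Section~\ref{sec:galois}.}


\section{Completed group algebras and analytic groups}\label{sec:analytic}

Except in \S~\ref{ssec:abstract}, subgroups are closed, and homomorphisms, cocycles and (co)homology are continuous.
We write $\len$ for the length of an $\calO$-module, and $X/\pi^n$ for $X/\pi^nX$.

\subsection{Preliminaries on coinvariants}\label{ssec:prelim}

For a pro-$p$ group $G$ put $\Lambda(G)=\calO[\![G]\!]$ and $\Omega(G)=k[\![G]\!]$.
Let $M$ be a finitely presented left $\Lambda(G)$-module.
If $N$ is a normal subgroup of $G$, then $M_N$ is finitely presented over $\Lambda(G/N)$.
If $U$ is an open subgroup, then $\Lambda(G)$ is free of rank $[G:U]$ over $\Lambda(U)$. Hence $M$ is finitely presented over $\Lambda(U)$, and $M_U$ is finitely generated over $\calO$.

For $n\geq0$ set
\[
 \nu_n(U)=\frac{\len(M_U/\pi^n)}{[G:U]}.
\]
From \eqref{eq:divisors} one reads off, for $n\geq1$,
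\begin{equation}\label{eq:difference}
 \nu_n(U)-\nu_{n-1}(U)=\frac{a_\infty(U)+\sum_{j\geq n}a_j(U)}{[G:U]},
\end{equation}
and also
\begin{equation}\label{eq:rank}
 \frac{a_\infty(U)}{[G:U]}=\lim_{n\to\infty}\frac{\nu_n(U)}{n}.
\end{equation}

\subsection{Analytic groups}\label{ssec:analytic}

We rely on the following known results.

\begin{fact}\label{fact:analytic}
Let $H$ be a torsion-free $p$-adic analytic pro-$p$ group.
\begin{itemize}
 \item[(i)] $\Omega(H)$ and $\Lambda(H)$ are Noetherian local domains of finite global dimension.
 In particular, they have division rings of fractions, and every finitely generated $\Omega(H)$-module has a finite resolution by finitely generated free modules.
 \item[(ii)] There is a descending chain $(H_i)_{i\geq1}$ of open normal subgroups with trivial intersection such that
 \[ \lim_{i\to\infty}\frac{\dim_k X_{H_i}}{[H:H_i]}=\rk X \]
 for every finitely generated $\Omega(H)$-module $X$, where $\rk X$ is the rank of $X$ over the division ring of fractions of $\Omega(H)$.
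\end{itemize}
\end{fact}

For (i) see \cite[Thm.~C]{AB} and the survey \cite{AB:survey}.
Part (ii) is due to M.~Harris \cite{harris}; see \cite[Thm.~2.1]{BLLS}.
It is enough to know (ii) for $k=\F_p$ and for some open normal subgroup $H'$ of $H$: a finite free resolution shows that restricting scalars to $\F_p[\![H']\!]$ multiplies ranks by $[k:\F_p][H:H']$.

Call a $\Lambda(H)$-module {\sl bounded} if it is finitely generated and killed by a power of $\pi$.
For such a module put
\[
 \lambda_H(X)=\sum_{s\geq0}\rk(\pi^sX/\pi^{s+1}X).
\]
This is the generalized $\mu$-invariant of \cite{howson}.
By the Schreier refinement theorem, $\lambda_H(X)$ may be computed from any finite filtration of $X$ whose factors are killed by $\pi$.
Thus $\lambda_H$ is additive on short exact sequences.
If $H$ is trivial, then $\lambda_H=\len$.

\begin{lem}\label{lem:harris}
For $H$ and $(H_i)$ as in Fact~\ref{fact:analytic}, and for every bounded $\Lambda(H)$-module $X$,
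\[ \lim_{i\to\infty}\frac{\len X_{H_i}}{[H:H_i]}=\lambda_H(X).\]
\end{lem}

\begin{proof}
Put $Y=X/\pi$, and choose an exact sequence $0\to L\to\Omega(H)^d\to Y\to0$.
The module $L$ is finitely generated, and $\rmH_1(H_i,\Omega(H))=0$, so
\[
 \dim_k\rmH_1(H_i,Y)=\dim_kL_{H_i}-d[H:H_i]+\dim_kY_{H_i}.
\]
Since $\rk L+\rk Y=d$, this is $o([H:H_i])$ by Fact~\ref{fact:analytic}--(ii).
The exact sequence
\[
 \rmH_1(H_i,Y)\longrightarrow(\pi X)_{H_i}\longrightarrow X_{H_i}\longrightarrow Y_{H_i}\longrightarrow0
\]
now gives the claim, by induction on the least $n$ with $\pi^nX=0$.
\end{proof}

\subsection{The affine group}\label{ssec:affine}

Put $q=p$ if $p$ is odd, and $q=4$ if $p=2$, so that $1+q\Z_p\simeq\Z_p$.
The group
\[
 \dbA_p=\left\{\begin{pmatrix}u&b\\0&1\end{pmatrix}\;\middle|\;u\in1+q\Z_p,\ b\in\Z_p\right\}
\]
is a torsion-free metabelian $p$-adic analytic pro-$p$ group.
For its subgroups, the limit in Lemma~\ref{lem:harris} is bounded by the length of the coinvariants of the whole group.
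The proof is the usual Euler characteristic argument (cf. \cite{howson}).

\begin{lem}\label{lem:affine}
Let $H$ be a subgroup of $\dbA_p$, and let $X$ be a bounded $\Lambda(H)$-module.
Then $\len X_H\geq\lambda_H(X)$.
\end{lem}

\begin{proof}
We use induction on $\dim H$, the case $H=\{1\}$ being clear.
If $H$ contains non-trivial matrices with $u=1$, let $Z$ be the subgroup of all matrices in $H$ with $u=1$. Otherwise let $Z=H$.
In both cases $Z\simeq\Z_p$ is normal in $H$, and $\bar H=H/Z$ is trivial or isomorphic to $\Z_p$.

For a bounded $\Lambda(H)$-module $Y$, the groups $\rmH_s(Z,Y)$ may be computed from a resolution of $Y$ by finitely generated free $\Lambda(H)$-modules.
Hence they are bounded $\Lambda(\bar H)$-modules, and they vanish for $s\geq2$ because $Z\simeq\Z_p$.
It follows that
\[
 \chi(Y)=\lambda_{\bar H}(Y_Z)-\lambda_{\bar H}(\rmH_1(Z,Y))
\]
is additive on short exact sequences.
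Moreover $\chi(\Omega(H))=1=\lambda_H(\Omega(H))$.
By Fact~\ref{fact:analytic}--(i), $\chi$ and $\lambda_H$ agree on finitely generated $\Omega(H)$-modules, and therefore on all bounded modules.
Applying the inductive hypothesis to $\bar H$, we get
\[
 \len X_H=\len(X_Z)_{\bar H}\geq\lambda_{\bar H}(X_Z)\geq\chi(X)=\lambda_H(X).\qedhere
\]
\end{proof}


\section{Growth of coinvariants}\label{sec:growth}

\subsection{Subgroups of index $p$}\label{ssec:indexp}

It is well known that $\nu_1(V)\leq\nu_1(U)$ whenever $V\subseteq U$ (cf. \cite{BLLS} and \cite[Prop.~11.2]{jaikin:survey}).
The functions $\nu_n$ with $n$ larger behave differently.

\begin{exam}\label{ex:nonmonotone}
Let $G=\langle g\rangle\simeq\Z_p$, $\calO=\Z_p$, and $M=\Lambda(G)/(1+g+\ldots+g^{p-1})$.
Then $M_G\simeq\Z/p$, while $M_U\simeq\Z_p^{p-1}$ for every proper open subgroup $U$.
Thus $\nu_n(G)=1$ and $\nu_n(G^p)=n(p-1)/p$, which exceeds $1$ for $n\geq3$.
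Along the chain $G\supset G^p\supset\ldots$, the quotient $a_\infty(U)/[G:U]$ first rises and then falls.
\end{exam}

In this example $\nu_n$ rises at a step where $\nu_1$ falls.
The next proposition shows that a rise of $\nu_n$ is always paid for, at a fixed rate, by the earlier functions $\nu_1,\ldots,\nu_{n-1}$.

Let $C$ be a group of order $p$. For a finitely generated $\calO[C]$-module $X$ put
\[
 \delta_n(X)=p\cdot\len(X_C/\pi^n)-\len(X/\pi^n).
\]
Define positive integers $c_{n,j}$, for $1\leq j\leq n$, by $c_{1,1}=1$ and, for $n\geq2$,
\begin{equation}\label{eq:weights}
 c_{n,j}=c_{n-1,j-1}\quad(2\leq j\leq n),\qquad c_{n,1}=p\sum_{j=2}^nj\,c_{n,j}.
\end{equation}
Note that $c_{n,n}=1$ for every $n$.

\begin{prop}\label{prop:weighted}
For every finitely generated $\calO[C]$-module $X$ and every $n\geq1$,
\[ \sum_{j=1}^nc_{n,j}\,\delta_j(X)\geq0. \]
\end{prop}

\begin{proof}
The ring $R=\calO[C]$ is local with residue field $k$.
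By Nakayama's lemma we may write $X=R^d/L$ with $d=\len(X_C/\pi)$.
Then
\[ \delta:=\delta_1(X)=pd-\dim_k X/\pi \]
is the dimension of the image of $L$ in $k[C]^d$.
In particular $\delta\geq0$, which is the case $n=1$.

Choose $x_1,\ldots,x_\delta\in L$ which map to a $k$-basis of this image.
Write $L\cap\pi R^d=\pi L'$, with $L'$ a submodule of $R^d$. Then
\[ L=\calO x_1+\ldots+\calO x_\delta+\pi L'. \]
Put $X'=R^d/L'$ and $Y=R^d/\pi L'$, and let $j\geq2$.
Multiplication by $\pi$ is injective on $R^d$ and on $(R^d)_C=\calO^d$, whence
\[
 \len(Y/\pi^j)=pd+\len(X'/\pi^{j-1}),\qquad \len(Y_C/\pi^j)=d+\len(X'_C/\pi^{j-1}).
\]
Therefore $\delta_j(Y)=\delta_{j-1}(X')$.

Now $X$ is a quotient of $Y$, and $X_C$ is the quotient of $Y_C$ by the $\calO$-span of $\delta$ elements. So
\[
 \len(X/\pi^j)\leq\len(Y/\pi^j),\qquad\len(X_C/\pi^j)\geq\len(Y_C/\pi^j)-j\delta,
\]
and we obtain
\[ \delta_j(X)\geq\delta_{j-1}(X')-pj\delta\qquad\text{for all }j\geq2. \]
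For $n\geq2$, multiply this inequality by $c_{n,j}$ and sum over $2\leq j\leq n$. By \eqref{eq:weights},
\[
 \sum_{j=2}^nc_{n,j}\,\delta_j(X)\geq\sum_{j=1}^{n-1}c_{n-1,j}\,\delta_j(X')-c_{n,1}\,\delta_1(X).
\]
The sum on the right is non-negative by induction on $n$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:convergence}}\label{ssec:convergence}

By \eqref{eq:difference}, one has $a_j(U)/[G:U]=2\nu_j(U)-\nu_{j-1}(U)-\nu_{j+1}(U)$ for finite $j$.
Thus Theorem~\ref{thm:convergence} is a consequence of part (i) below.

\begin{thm}\label{thm:limit}
Let $G$ be a pro-$p$ group, $M$ a finitely presented $\Lambda(G)$-module, and $n\geq1$.
\begin{itemize}
 \item[(i)] The limit $\mu_n(G,M)=\lim_U\nu_n(U)$ exists.
 \item[(ii)] If $\calN$ is a family of normal subgroups of $G$, directed by reverse inclusion and with trivial intersection, then
 \[ \mu_n(G,M)=\lim_{N\in\calN}\mu_n(G/N,M_N). \]
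\end{itemize}
\end{thm}

\begin{proof}
Put $\Psi_n(U)=\sum_{j=1}^nc_{n,j}\,\nu_j(U)$.
If $V$ has index $p$ in the open subgroup $U$, then $V$ is normal in $U$, and $M_V$ is an $\calO[U/V]$-module with coinvariants $M_U$.
Proposition~\ref{prop:weighted} gives
\[
 \Psi_n(U)-\Psi_n(V)=\frac1{[G:V]}\sum_{j=1}^nc_{n,j}\,\delta_j(M_V)\geq0.
\]
Any inclusion of open subgroups of a pro-$p$ group is a succession of inclusions of index $p$.
Hence $\Psi_n$ is monotone, and it converges to its infimum.
Since $c_{n,n}=1$, part (i) follows by induction on $n$.

The same argument for $G/N$ shows that
\[ \sum_{j=1}^nc_{n,j}\,\mu_j(G/N,M_N)=\inf_{U\supseteq N}\Psi_n(U). \]
By compactness, every open subgroup of $G$ contains a member of $\calN$.
So, as $N$ runs through $\calN$, the right-hand side decreases to $\inf_U\Psi_n(U)=\sum_jc_{n,j}\,\mu_j(G,M)$.
Induction on $n$ yields (ii).
\end{proof}

\begin{cor}\label{cor:integral}
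If $G$ is an inverse limit of torsion-free $p$-adic analytic pro-$p$ groups, then $\mu_n(G,M)\in\Z$ for all $n$ and $M$.
\end{cor}

\begin{proof}
If $G/N$ is torsion-free and analytic, then $\mu_n(G/N,M_N)=\lambda_{G/N}(M_N/\pi^n)$ by Lemma~\ref{lem:harris}, and this is an integer.
Apply Theorem~\ref{thm:limit}--(ii).
\end{proof}

\begin{rem}
Theorem~\ref{thm:limit} does not give the limit of $a_\infty(U)/[G:U]$: in view of \eqref{eq:rank}, one would have to interchange the limits in $n$ and in $U$.
For 1-cyclotomic groups this will be justified by Proposition~\ref{prop:lower}.
\end{rem}


\section{1-cyclotomic pro-$p$ groups}\label{sec:cyc}

\subsection{Lifting characters}\label{ssec:lifting}

Let $G$ be a profinite group and $\theta\colon G\to1+p\Z_p$ a homomorphism.
Let $\Z_p(\theta)$ be the module $\Z_p$ on which $G$ acts through $\theta$.
The action on $\Z_p(\theta)/p=\Z/p$ is trivial.
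The following notion comes from \cite{dcf,eq,qw}.

\begin{defin}\label{def:cyc}
The pair $(G,\theta)$ is {\sl 1-cyclotomic} if the reduction map
\[ \rmH^1(U,\Z_p(\theta)/p^n)\longrightarrow\rmH^1(U,\Z/p) \]
is onto for all open subgroups $U\subseteq G$ and all $n\geq1$.
A pro-$p$ group is {\sl 1-cyclotomic} if it belongs to such a pair.
\end{defin}

The property passes to open subgroups.
After replacing $G$ with a subgroup of index at most $2$, one has $\theta(G)\subseteq1+q\Z_p$.

\begin{lem}\label{lem:lift}
Let $(G,\theta)$ be 1-cyclotomic, and let $U$ be an open subgroup with $\theta(U)\subseteq1+q\Z_p$.
For every homomorphism $\alpha\colon U\to\Z/p$ there is a homomorphism $\rho\colon U\to\dbA_p$ with $\Ker(\rho)\subseteq\Ker(\alpha)$.
\end{lem}

\begin{proof}
Put $T_n=\Z_p(\theta)/p^n$.
We first show, by induction on $n$, that $\rmH^1(U,T_{n+1})\to\rmH^1(U,T_n)$ is onto.
For $n=1$ this is the hypothesis.
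For $n\geq2$, take $x\in\rmH^1(U,T_n)$.
After subtracting the image of a class in $\rmH^1(U,T_{n+1})$ with the same reduction modulo $p$, we may assume that $x$ comes from $\rmH^1(U,pT_n)$.
The map $pT_{n+1}\to pT_n$ is isomorphic to $T_n\to T_{n-1}$, so $x$ lifts by induction.

Since coboundaries lift, so do cocycles.
Hence $\alpha$ is the reduction of a cocycle $b\colon U\to\Z_p(\theta)$.
The identity $b(gh)=b(g)+\theta(g)b(h)$ says that
\[ \rho(g)=\begin{pmatrix}\theta(g)&b(g)\\0&1\end{pmatrix} \]
is a homomorphism, and $\rho(g)=1$ implies $\alpha(g)=0$.
\end{proof}

\subsection{Torsion-free quotients}\label{ssec:quotients}

The next lemma follows the idea of Carlsson and Joshua \cite{CJ}, who work with abelian target groups.

\begin{lem}\label{lem:quotient}
Let $U$ be an open normal subgroup of a profinite group $G$.
Suppose that for every subgroup $V\supseteq U$ with $V/U$ of prime order we are given a homomorphism $\rho_V\colon V\to A_V$ to a torsion-free profinite group, with $\Ker(\rho_V)\subseteq U$.
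Then $G$ has a normal subgroup $N\subseteq U$ such that $G/N$ is torsion-free and $U/N$ embeds in a finite product of copies of the groups $A_V$.
\end{lem}

\begin{proof}
There are finitely many subgroups $V$, and each $\Ker(\rho_V)$ has finitely many conjugates in $G$, as its normalizer is open.
Let $N$ be the intersection of $U$ with all these conjugates.
Then $U/N$ embeds in a product as stated, so it is torsion-free.

Suppose that $xN$ has prime order $\ell$ in $G/N$.
Then $x\notin U$, and $V=\langle x\rangle U$ contains $U$ with index $\ell$.
As $x^\ell\in N\subseteq\Ker(\rho_V)$ and $A_V$ is torsion-free, we get $x\in\Ker(\rho_V)\subseteq U$, a contradiction.
\end{proof}

Call a normal subgroup $N$ of a pro-$p$ group $G$ {\sl admissible} if $G/N$ is torsion-free, solvable and $p$-adic analytic.
Finite intersections of admissible subgroups are admissible.

\begin{prop}\label{prop:admissible}
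Let $G$ be a pro-$p$ group. The admissible subgroups of $G$ have trivial intersection in each of the following cases:
\begin{itemize}
 \item[(i)] $(G,\theta)$ is 1-cyclotomic for some $\theta$ with $\theta(G)\subseteq1+q\Z_p$;
 \item[(ii)] $G$ is torsion-free and has an open 1-cyclotomic subgroup.
\end{itemize}
In particular, $G$ is torsion-free in case {\rm(i)}.
\end{prop}

\begin{proof}
(i) Let $U$ be an open normal subgroup.
For each $V\supseteq U$ with $[V:U]=p$, apply Lemma~\ref{lem:lift} to a character of $V$ with kernel $U$.
Lemma~\ref{lem:quotient} then gives a normal subgroup $N\subseteq U$ such that $G/N$ is torsion-free and $U/N$ embeds in a finite power of $\dbA_p$.
As $G/U$ is a finite $p$-group, $N$ is admissible.

(ii) We use a compactness argument, of a kind familiar from the study of finite extensions in \cite{LS,FL}.
Choose an open normal subgroup $G_0$ of $G$ which satisfies (i).
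Let $\calN$ be the family of admissible subgroups of $G_0$ which are normal in $G$.
An admissible subgroup of $G_0$ has finitely many conjugates in $G$, all of them admissible in $G_0$.
So $\calN$ is directed and has trivial intersection.

For $N\in\calN$ consider the closed set
\[ S_N=\{\,x\in G\smallsetminus G_0\mid x^p\in N\,\}. \]
Since $G$ is torsion-free, these sets have empty intersection. Hence $S_{N_0}=\varnothing$ for some $N_0\in\calN$.
If $N\in\calN$ and $N\subseteq N_0$, then $G/N$ has no element of order $p$, either inside or outside $G_0/N$.
Thus all such $N$ are admissible in $G$.
\end{proof}

\subsection{A lower bound for coinvariants}\label{ssec:lower}

Although $\nu_n$ need not be monotone, over a 1-cyclotomic group as in Proposition~\ref{prop:admissible}--(i) it never falls below its limit.

\begin{prop}\label{prop:lower}
Let $G$ be a pro-$p$ group, and let $G_0$ be an open subgroup such that $(G_0,\theta)$ is 1-cyclotomic and $\theta(G_0)\subseteq1+q\Z_p$.
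For every finitely presented $\Lambda(G)$-module $M$, every open subgroup $U\subseteq G_0$ and every $n\geq1$,
\[ \nu_n(U)\geq\mu_n(G,M). \]
\end{prop}

\begin{proof}
We claim that, for all open subgroups $V\subseteq U\subseteq G_0$ and all $\varepsilon>0$, there is an open subgroup $W\subseteq V$ with $\nu_n(W)\leq\nu_n(U)+\varepsilon$.
This suffices: by Theorem~\ref{thm:limit}--(i), we may choose $V$ so small that $\nu_n(W)\geq\mu_n(G,M)-\varepsilon$ for all open $W\subseteq V$.

We prove the claim by induction on $[U:V]$. If $V=U$, take $W=U$.
Otherwise choose a non-trivial $\alpha\colon U\to\Z/p$ which vanishes on $V$, and let $\rho\colon U\to\dbA_p$ be as in Lemma~\ref{lem:lift}.
Put $N=\Ker(\rho)$, $H=U/N$ and $X=M_N/\pi^n$.
Let $U_i\subseteq U$ be the preimage of the subgroup $H_i$ of Fact~\ref{fact:analytic}.
By Lemmas~\ref{lem:affine} and~\ref{lem:harris},
\[
 \len(M_U/\pi^n)=\len X_H\geq\lambda_H(X)=\lim_{i\to\infty}\frac{\len(M_{U_i}/\pi^n)}{[U:U_i]}.
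\]
Dividing by $[G:U]$, we find $\nu_n(U)\geq\lim_i\nu_n(U_i)$.

The subgroups $U_i$ decrease to $N\subseteq\Ker(\alpha)$.
So, for $i$ large, $U_i\subseteq\Ker(\alpha)$ and $\nu_n(U_i)\leq\nu_n(U)+\varepsilon/2$.
For such an $i$,
\[ [U_i:U_i\cap V]\leq[\Ker(\alpha):V]<[U:V]. \]
The inductive hypothesis, applied to $U_i\cap V\subseteq U_i$ and $\varepsilon/2$, provides $W$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cyc}}\label{ssec:proofcyc}

\begin{proof}[Proof of Theorem~\ref{thm:cyc}]
Part (i) is Proposition~\ref{prop:admissible}--(ii).

(ii) Write $\mu_n=\mu_n(G,M)$ and $\mu_0=0$. These are integers, by (i) and Corollary~\ref{cor:integral}.
By \eqref{eq:difference}, the differences $\beta_n=\mu_n-\mu_{n-1}$ form a non-increasing sequence of non-negative integers.
Hence there are $n_0$ and $\beta$ such that $\beta_n=\beta$ for all $n\geq n_0$.
For finite $j$, equation \eqref{eq:difference} gives
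\[ m_j=\beta_j-\beta_{j+1}\in\Z, \]
which vanishes for $j\geq n_0$.

It remains to treat $j=\infty$. Taking $n=n_0$ in \eqref{eq:difference}, we get
\[ \limsup_U\frac{a_\infty(U)}{[G:U]}\leq\beta. \]
Choose an open subgroup $G_0$ as in Proposition~\ref{prop:lower}.
For every open $U\subseteq G_0$, that proposition and \eqref{eq:rank} give
\[ \frac{a_\infty(U)}{[G:U]}=\lim_{n\to\infty}\frac{\nu_n(U)}{n}\geq\lim_{n\to\infty}\frac{\mu_n}{n}=\beta. \]
So $m_\infty$ exists and equals $\beta$.
Finally, $m_\infty+\sum_jm_j=\beta_1=\mu_1$, and $\mu_1$ is the limit of $\dd(M_U)/[G:U]$.

(iii) Let $\calN$ be the directed family of admissible subgroups.
For $N\in\calN$ let $D_N$ be the division ring of fractions of $\Lambda(G/N)$.
Choose an ultrafilter on $\calN$ containing all the sets $\{N'\in\calN\mid N'\subseteq N\}$, and let $D$ be the corresponding ultraproduct of the $D_N$. This is a division ring.
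As $\Lambda(G)=\varprojlim\Lambda(G/N)$, a non-zero element of $\Lambda(G)$ has non-zero image in $D_N$ for all sufficiently small $N$.
Hence $\Lambda(G)\to D$ is injective.
The same argument applies to $\Omega(G)$.
\end{proof}


\section{Galois groups}\label{sec:galois}

\subsection{Kummer theory over an arbitrary field}\label{ssec:kummer}

The 1-cyclotomicity of $G_{\K}(p)$ is usually stated for fields with a primitive $p$-th root of unity (cf. \cite{eq,qw}).
We need it without this assumption, and we include the short proof.

\begin{prop}\label{prop:kummer}
For every field $\K$ there is a homomorphism $\theta_p\colon G_{\K}\to1+p\Z_p$ such that both $(G_{\K},\theta_p)$ and $(G_{\K}(p),\theta_p)$ are 1-cyclotomic.
\end{prop}

\begin{proof}
Let $U$ be an open subgroup of $G_{\K}$.
If $\K$ has characteristic $p$, take $\theta_p=1$.
Then $U$ has cohomological $p$-dimension at most $1$ (see \cite[Ch.~VI, \S~1]{nsw}), so the required maps are onto.

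Otherwise, write the $p$-adic cyclotomic character as $\omega\theta_p$, where $\theta_p$ takes values in $1+p\Z_p$ and $\omega$ has order dividing $p-1$.
Put $U_0=U\cap\Ker(\omega)$, with fixed field $\dbL$.
As a $U_0$-module, $\Z_p(\theta_p)/p^n$ is the group of $p^n$-th roots of unity.
By Kummer theory, the map
\[ \rmH^1(U_0,\Z_p(\theta_p)/p^n)\longrightarrow\rmH^1(U_0,\Z/p) \]
is identified with the surjection $\dbL^\times/\dbL^{\times p^n}\to\dbL^\times/\dbL^{\times p}$.
Since $U/U_0$ has order prime to $p$, taking $U/U_0$-invariants preserves surjectivity and yields the corresponding map for $U$.
Thus $(G_{\K},\theta_p)$ is 1-cyclotomic.

In either case $\theta_p$ factors through $G_{\K}(p)$.
The kernel of $G_{\K}\to G_{\K}(p)$ acts trivially on $\Z_p(\theta_p)/p^n$ and has no non-trivial $p$-quotient.
By inflation--restriction, an open subgroup of $G_{\K}(p)$ and its preimage in $G_{\K}$ have the same first cohomology with these coefficients.
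\end{proof}

\subsection{Proof of Theorem~\ref{thm:galois}}\label{ssec:proofgalois}

\begin{proof}[Proof of Theorem~\ref{thm:galois} and Corollary~\ref{cor:division}]
The group $G=G_{\K}(p)$ is 1-cyclotomic by Proposition~\ref{prop:kummer}, so the corollary follows from Theorem~\ref{thm:cyc}--(iii).

If $p$ is odd or $\K$ has characteristic $p$, then $G$ is torsion-free by Proposition~\ref{prop:admissible}--(i).
If $p=2$ and the characteristic is not $2$, a theorem of E.~Becker \cite{becker} says that $G$ has torsion only if $\K$ is formally real.
Hence $G$ is torsion-free whenever $e=1$, and Theorem~\ref{thm:cyc}--(ii) applies.

If $e=2$, let $G_0$ be the subgroup of index $2$ which fixes $\sqrt{-1}$.
Then $\theta_2(G_0)\subseteq1+4\Z_2$, so $G_0$ is torsion-free.
Apply Theorem~\ref{thm:cyc}--(ii) to $M$ as a $\Lambda(G_0)$-module.
The open subgroups $U$ of $G_0$ are cofinal among those of $G$, and $[G:U]=2[G_0:U]$, so every limit for $G$ is half of the corresponding limit for $G_0$.
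\end{proof}

\begin{exam}\label{ex:real}
Let $\K$ be formally real and $p=2$.
A real closure of $\K$ gives an involution $\sigma\in G=G_{\K}(2)$.
Put $M=\Lambda(G)/\Lambda(G)(\sigma-1)$.
If $U$ is an open normal subgroup with $\sigma\notin U$, then $M_U$ is free of rank $[G:U]/2$ over $\calO$.
Thus $m_\infty=1/2$.
\end{exam}

Here is a consequence which can be stated in terms of the field alone.

\begin{cor}\label{cor:gradient}
Suppose that $\K$ contains a primitive $p$-th root of unity and that $\K^\times/\K^{\times p}$ is finite.
As $\dbL$ runs through the finite subextensions of $\K(p)/\K$, the quotient
\[ \frac{\dim_{\F_p}(\dbL^\times/\dbL^{\times p})}{[\dbL:\K]} \]
converges to an element of $\frac1e\Z$.
\end{cor}

\begin{proof}
Put $G=G_{\K}(p)$. If $G$ is finite, the limit is $0$, so assume that $G$ is infinite.
The group $\rmH^1(G,\Z/p)$ is finite by Kummer theory, and $\rmH^2(G,\Z/p)$ is generated by cup-products by the Merkurjev--Suslin theorem (see \cite[Ch.~VI, \S~4]{nsw}).
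Hence $G$ is finitely presented, and so is the augmentation ideal $I$ of $\Z_p[\![G]\!]$ as a module.
For $U=\Gal(\K(p)/\dbL)$ there is an exact sequence
\[ 0\longrightarrow U^{\mathrm{ab}}\longrightarrow I_U\longrightarrow\Z_p^{[G:U]-1}\longrightarrow0, \]
which splits.
So $\dim_{\F_p}(\dbL^\times/\dbL^{\times p})=\dd(I_U)-[G:U]+1$, and Theorem~\ref{thm:galois} gives the claim.
\end{proof}

\subsection{Abstract subgroups of absolute Galois groups}\label{ssec:abstract}

We use three known results.
\begin{itemize}
 \item[(a)] Torsion-free elementary amenable groups, in particular torsion-free virtually solvable groups, satisfy the strong Atiyah conjecture \cite{linnell}.
 \item[(b)] The group algebra of such a group over any field is an Ore domain \cite{KLM}.
 \item[(c)] Let $\Gamma$ be finitely generated, and let $(\Gamma_i)$ be a descending chain of normal subgroups with trivial intersection and sofic (for instance, amenable) quotients. Then the von Neumann rank of a matrix over $\dbC[\Gamma]$ is the limit of the ranks of its images over $\dbC[\Gamma/\Gamma_i]$ \cite{jaikin:base}.
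\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
The group $G=G_{\K}$ is torsion-free by the Artin--Schreier theorem.
For each prime $\ell$ let $\theta_\ell$ be as in Proposition~\ref{prop:kummer}, and put $G_0=\theta_2^{-1}(1+4\Z_2)$.
As $U$ runs through the open normal subgroups of $G$, the closed sets $\{x\in G\smallsetminus G_0\mid x^2\in U\}$ have empty intersection.
So, for all sufficiently small $U$, every subgroup $V\supseteq U$ with $[V:U]=2$ lies in $G_0$.

Fix such a $U$.
Whenever $V/U$ has prime order $\ell$, Lemma~\ref{lem:lift} gives a homomorphism $V\to\dbA_\ell$ with kernel contained in $U$.
By Lemma~\ref{lem:quotient}, $U$ contains a closed normal subgroup $N$ of $G$ such that $G/N$ is torsion-free and virtually metabelian.
Hence the closed normal subgroups with this last property form a directed family $\calN$ with trivial intersection.

By (b), each $F[G/N]$ embeds in a division ring.
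Every finite subset of $\Gamma$ maps injectively to $G/N$ for all sufficiently small $N\in\calN$.
So $F[\Gamma]$ embeds in an ultraproduct of these division rings, as in the proof of Theorem~\ref{thm:cyc}--(iii).

A matrix over $\dbC[\Gamma]$ is defined over a finitely generated subgroup, and its von Neumann rank can be computed there.
We may therefore assume that $\Gamma$ is finitely generated, hence countable.
Choose a descending chain $(N_i)$ in $\calN$ such that the groups $\Gamma_i=\Gamma\cap N_i$ have trivial intersection.
By (a) and (c), the rank of the matrix is a limit of integers, so it is an integer.
\end{proof}

If $\K$ is formally real and $\Gamma\subseteq G_{\K}$, then Theorem~\ref{thm:abstract} applies to $\Gamma\cap G_{\K(\sqrt{-1})}$, which has index at most $2$ in $\Gamma$.
Thus all von Neumann ranks over $\dbC[\Gamma]$ lie in $\frac12\Z$.
This is optimal if $\Gamma$ contains an involution.
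Our argument does not give integrality for a torsion-free $\Gamma$ whose closure contains an involution, which leaves the following case open.

\begin{question}
Does every torsion-free abstract subgroup of $G_{\Q}$ satisfy the strong Atiyah conjecture?
\end{question}


\end{document}
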